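\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sp}{sp}
\DeclareMathOperator{\re}{Re}
\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\P{\mathbb{P}}\def\K{\mathbb{K}}\def\HH{\mathbb{H}}
\def\cA{\mathcal{A}}\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}\def\cK{\mathcal{K}}\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}\def\cO{\mathcal{O}}\def\cP{\mathcal{P}}\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\s{\sigma}\def\Si{\Sigma}\def\Ga{\Gamma}
\def\CR{\mathrm{CR}}\def\vir{\mathrm{vir}}\def\dd{\mathrm{d}}
\newcommand{\halfline}{\vskip6pt}

\numberwithin{equation}{section}
\theoremstyle{plain}
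\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[A mirror theorem in any Kodaira dimension]{A mirror theorem for the whole cohomology of toric complete intersections of any Kodaira dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a general complete intersection of nef Cartier divisors in a projective toric orbifold, with no condition on its canonical class. We prove that the quantum connection on the whole cohomology of $Y$, primitive and non-toric classes included, is the Gauss--Manin connection of a toric Calabi--Yau Landau--Ginzburg model. When the adjoint class is nef, we also prove that the variation of Hodge structure of $Y$ is the quantum connection of the mirror, and that the two Hodge diamonds are rotations of each other. More generally, we prove the conjecture of Gross, Katzarkov and Ruddat on arbitrary dual cones whenever both canonical classes are nef; it fails without this hypothesis. For Batyrev--Borisov pairs we obtain Hodge-theoretic mirror symmetry in every cohomological degree.
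\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Two theorems justify calling Batyrev--Borisov duals mirror partners: their Hodge diamonds are rotations of each other \cite{BB96}, and periods of one compute genus zero Gromov--Witten invariants of the other \cite{Giv}. Rossi's framed duality \cite{Rossi} was designed to give mirror partners to toric complete intersections of any Kodaira dimension. For projective hypersurfaces of general type it matches numbers of moduli, but not Hodge diamonds \cite[\S5]{Rossi}. A mirror theorem in terms of Landau--Ginzburg (LG) models was left as an open problem \cite[\S3.6, \S8]{Rossi}.

The present paper proves a mirror theorem in every Kodaira dimension. In place of Rossi's LG model we use the one of Clarke \cite{Clarke} and Gross, Katzarkov and Ruddat \cite{GKR}; Example~\ref{ex:Pn} compares the two. Let $Y$ be cut out of a projective toric orbifold $X$ by a general section of a sum $E$ of $r$ nef line bundles. A triangulation of their Cayley polytope gives a toric Calabi--Yau orbifold $\check P$ of dimension $n=\dim Y+2r$, and the fan of the total space of $E^\vee$ gives a potential $\check W$ on $\check P$. We work near the large complex structure limit, on a domain $\cU$ which contains exactly those critical points whose critical values stay bounded. Our main result, Theorem~\ref{thm:A}, is an isomorphism
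\begin{equation}\label{eq:main}
\bigoplus_{q-p=j}H^{p,q}_{\CR}(Y)\otimes R\ \cong\ \HH^{n+j}_{\mathrm{orb}}\big(\cU,(\Omega^\bullet,z\dd+\dd\check W\wedge)\big)\qquad\text{for every }j,
\end{equation}
which takes the quantum connection to the Gauss--Manin connection, the $z$-direction included. Here $R$ is a ring of series in $z$ and in the parameters. Neither $K_Y$ nor $-K_Y$ has to be nef, and no nef partition or unimodular triangulation is required. We now describe what is new.

\halfline\noindent\textbf{The whole quantum connection.}
The genus zero mirror theorems of \cite{Giv,CG,Iri,MM,RS} describe the classes restricted from $X$. The other classes can carry non-trivial quantum corrections (Example~\ref{ex:nonic}). For a class of Batyrev pairs, a statement on the whole cohomology follows from homological mirror symmetry \cite{GHHPS,GS}. Formula \eqref{eq:main} gives one for all Batyrev--Borisov pairs (Corollary~\ref{cor:BB}). In general type it answers the question, raised in the introduction of \cite{GKR}, whether the mirrors constructed there compute Gromov--Witten invariants.

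\halfline\noindent\textbf{Hodge diamond symmetry.}
Gross, Katzarkov and Ruddat conjectured that the vanishing cohomologies of the LG models attached to any two dual cones have rotated Hodge diamonds \cite[Conj.~0.2]{GKR}. They proved this for ample hypersurfaces of non-negative Kodaira dimension in toric manifolds, when the Newton polytope has a suitable unimodular triangulation. Theorem~\ref{thm:GKR} proves the conjecture, also for orbifolds, whenever the two canonical classes are nef. This hypothesis cannot be dropped (Remark~\ref{rem:fail}). It is opposite to the convexity hypothesis under which Harder and Lee \cite{HL} prove a duality of irregular Hodge numbers; they reach hypersurfaces of general type only by changing the potential. Without any sign condition, the Hodge diamond of a smooth $Y$ can be read off from the monodromy of the mirror (Corollary~\ref{cor:mon}).

\halfline\noindent\textbf{The other direction.}
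If $K_X+c_1(E)$ is nef, the variation of Hodge structure of $Y$ is the quantum connection on the vanishing cohomology of the mirror (Theorem~\ref{thm:B}). So the duality exchanges $A$- and $B$-models in general type, as it does for Calabi--Yau varieties.

\halfline\noindent\textbf{The method and its sources.}
We split both sides of \eqref{eq:main} by the decomposition theorem, and match the summands by the mirror theorem for toric stacks \cite{CCIT}. The new geometric step is a quantum Serre duality for all classes (Theorem~\ref{thm:serre}), of the kind anticipated in the introduction of \cite{IMM}. The splitting over pairs of dual faces goes back to Borisov and Mavlyutov \cite{BM}. The complex of \S\ref{sec:GM} is a completed version of the one introduced by Borisov \cite{Bor} for reflexive Gorenstein cones; Wang \cite{Wang} uses a similar complex for irregular Hodge numbers. The action of stable maps on vanishing cohomology is taken from \cite[\S5.1]{COZZ}, and narrow quantum connections from \cite{Sho}. The relation between ambient quantum cohomology and intersection cohomology is due to Reichelt and Sevenheck \cite{RS}.

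\halfline
Notation is fixed in \S\ref{sec:prel}. Hodge numbers are computed in \S\ref{sec:hodge}, and the Gauss--Manin system in \S\ref{sec:GM}. In \S\ref{sec:mirror} we prove a mirror theorem for dual LG models, which \S\ref{sec:CI} applies to complete intersections. Examples and open problems are collected in \S\ref{sec:open}.

\section{Preliminaries and notation on dual pairs}\label{sec:prel}

Cohomology has complex coefficients, so that for orbifolds it can be computed on coarse spaces.

\subsection{Dual pairs}
Let $N,M$ be dual lattices of rank $n$, and let $\s\subset N_\R$, $\check\s\subset M_\R$ be dual rational polyhedral cones, both of dimension $n$. Let $\Si$ be a simplicial fan with support $\s$ which admits a strictly convex piecewise linear function. Let $b_1,\dots,b_m$ be its primitive ray generators, $P$ its toric orbifold and $D_1,\dots,D_m$ the toric divisor classes. Choose in the same way a fan $\check\Si$ on $\check\s$, with toric orbifold $\check P$. We call $(P,\check P)$ a \emph{dual pair}. A check on a symbol means that the two roles are exchanged.

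Write $k\in\s$ as $\sum\Psi_i(k)b_i$, using the rays of a cone of $\Si$ containing $k$, and put $|k|=\sum\Psi_i(k)$. The class $K_P$ is nef if and only if $|\cdot|$ is concave. The components of the inertia orbifold $IP$ are indexed by the \emph{box points}, that is, the $v\in\s\cap N$ with all $\Psi_i(v)<1$. The component of $v$ has age $|v|$, and it is the orbit closure of the smallest cone containing $v$ \cite{BCS}.

\subsection{Narrow cohomology of a face}
For a face $G$ of $\s$, let $G^\circ$ be its relative interior, $G^*=\check\s\cap G^\perp$ the dual face and $N_G\subset N_\C$ its span. Let $A_G=\bigoplus_{k\in G\cap N}\C\phi_k$, with $\deg\phi_k=|k|$. The product $\phi_k\phi_l$ is $\phi_{k+l}$ if $k,l$ lie in a common cone of $\Si$, and is zero otherwise. An element $\chi\in M_\C$ acts as $\sum_{b_i\in G}\langle\chi,b_i\rangle\phi_{b_i}$. The $\phi_k$ with $k\in G^\circ$ span an ideal $A_G^\circ$. Both $A_G$ and $A_G^\circ$ are Cohen--Macaulay, hence finite and free over $\Sym(M_\C/G^\perp)$ (see \cite{BCS,BM}). Put
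\[
H_G=A_G/M_\C A_G,\qquad L_G=\text{the image of }A_G^\circ\text{ in }H_G .
\]
Let $P_G$ be the toric orbifold of $\Si|_G$ in the lattice $N\cap N_G$. Then $A_G$ and $A_G^\circ$ are its equivariant Chen--Ruan cohomology without and with compact support. So $H_G^i=H^{2i}_\CR(P_G)$, and $L_G$ is the image of the compactly supported cohomology, called narrow cohomology in \cite{Sho}. Poincar\'e duality gives
\begin{equation}\label{eq:PD}
\dim L_G^i=\dim L_G^{\dim G-i}.
\end{equation}

\subsection{Correspondences}\label{ssec:corr}
Let $U=\Spec\C[\check\s\cap M]$, with the proper map $\pi:IP\to U$. Put $\cP=R\pi_*\C$, where degrees and Hodge types are shifted by the age on each component. The orbit $O_G\subset U$ has closure $\Spec\C[G^*\cap M]$. Let $\cI_G$ be the intersection complex of this closure, normalized to be $\C$ in degree $0$ on $O_G$. Then
\begin{equation}\label{eq:dec}
\cP\cong\bigoplus_{G,i}L_G^i\otimes\cI_G(-i)[-2i]
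\end{equation}
as complexes of Hodge modules. Indeed, near $O_G$ the map $\pi$ is the product of $O_G$ with the analogous map for $P_G$. Hence the local systems in the decomposition theorem \cite{Saito} are constant, and the stalk of $\cP$ on $O_G$ is $H_G$. By the support conditions, the multiplicity space of $\cI_G$ is the image of the costalk along $O_G$ in this stalk, which is $L_G$.

Let $\cH=\Ext^*(\cP,\cP)$. This is the Borel--Moore homology of $IP\times_UIP$, and it acts by convolution on the cohomology of $IP$ with supports in the preimage of any closed subset of $U$ \cite[\S8.6]{CGi}. It acts on stalks and costalks, so it acts on $H_G$ and preserves $L_G$. The restriction $H_\s\to H_G$ is $\cH$-linear and onto. Thus \emph{the action $h_G$ of $h\in\cH$ on $L_G$ is determined by the action of $h$ on $H_\s=H^*_\CR(P)$.}

\subsection{Parameters}\label{ssec:par}
Fix a finite set $S\subset\s\cap N$ containing all $b_i$. Let $\nu$ be a common denominator of the numbers $\Psi_i(k)$, $k\in\s\cap N$, and $D_i\cdot\beta$, $\beta$ a curve class. Fix a function $\omega$ on $\s$, linear on the cones of $\Si$, with $\omega(b_i)\in\nu\Z$. We require $\omega(k+l)\le\omega(k)+\omega(l)$, with equality only for $k,l$ in a common cone. Put $\omega_{b_i}=\omega(b_i)$, and choose integers $\omega_k>\omega(k)$ for the other $k\in S$. With independent variables $c_k$, set
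\[
\cO=\C(c_k^{1/\nu}:k\in S)[[t]],\qquad\K=\cO[1/t],\qquad y_k=c_kt^{\omega_k},
\]
and give $\K$ its $t$-adic absolute value. Write $y^{\Psi(k)}=\prod y_{b_i}^{\Psi_i(k)}$ and $y^\beta=\prod y_{b_i}^{D_i\cdot\beta}$. For effective $\beta\neq0$ we have $y^\beta\in t\cO$. Let $R^+$ be the $t$-adic completion of $\cO[z]$. Then $R=R^+[1/t]$ is the ring of analytic functions on the disc $|z|\le1$ over $\K$.

The letter $\xi$ denotes any of the derivations $\partial_k=c_k\partial/\partial c_k$ and $t\partial_t$ of $\K$. A \emph{graded connection} on an $R$-module consists of operators $z\nabla_\xi$ and $\Gr$, satisfying the Leibniz rule for $z\xi$ and for $z\partial_z+\sum\partial_k$ respectively. It extends to the $z$-direction by $\nabla_{z\partial_z}=\Gr-\sum\nabla_{\partial_k}$.

\subsection{Quantum connections}
Let $Z$ be $P$ or a projective suborbifold of $P$, and let $\tau\in H_\s\otimes t\cO$. Define an operator on $H^*_\CR(Z)$ by
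\begin{equation}\label{eq:M}
M_Z(\tau)\alpha=\alpha+\sum_{(\beta,s)\ne(0,0)}\frac{Q^\beta}{s!}\,\ev_{2*}\Big(\frac{\ev_1^*\alpha\prod_{j\ge3}\ev_j^*\tau}{z-\psi_2}\cap[\overline{\cM}_{0,2+s}(Z,\beta)]^\vir\Big).
\end{equation}
Here $\beta$ is a curve class of $P$, and $\ev_{2*}$ includes the inversion of the inertia orbifold and the usual locally constant factor \cite{AGV}. We take $Q^\beta=y^\beta$ for $Z=P$; a sign will be inserted for complete intersections. With $D_\xi=\sum_i(\xi y_{b_i}/y_{b_i})D_i$, the \emph{quantum connection at $\tau$} on $H^*_\CR(Z)\otimes R$ is
\begin{equation}\label{eq:qc}
z\nabla_\xi=z\xi+(D_\xi+\xi\tau)\star_\tau=M_Z(\tau)^{-1}\circ(z\xi+D_\xi)\circ M_Z(\tau).
\end{equation}
The second equality is the standard consequence of the topological recursion and divisor equations. On classes of Hodge type $(p,q)$ we put $\Gr=z\partial_z+\sum\partial_k+p$. We call $\tau$ \emph{homogeneous} if $\Gr\tau=\tau$.

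Complete curves in $P$ are contracted in $U$, so $(\ev_1,\ev_2)$ is a proper map to $IP\times_UIP$. Hence the coefficients of $M_P(\tau)$ come from $\cH$, and so do the $D_i$. Therefore \eqref{eq:qc} induces graded connections on $H_G\otimes R$ and on $L_G\otimes R$.

\section{Vanishing cohomology and Hodge diamond symmetry}\label{sec:hodge}

In this section $K_{\check P}$ is nef. Choose a set of lattice points $a\in\check\s$ with $|a|=1$ which contains the ray generators of $\check\Si$. Let $W$ be a general complex linear combination of the corresponding characters. It is a function on $U$, hence on $IP$, and its Newton polyhedron is $\{a\in\check\s:|a|\ge1\}$.

Normalize vanishing cycles by the triangle $\varphi_W\cF\to\cF|_{W=0}\to\psi_W\cF$, so that $\varphi_W$ preserves perverse sheaves. Put
\[
\Phi(\cF)=\HH^*(W^{-1}(0),\varphi_W\cF),\qquad H(P,W)=\Phi(\cP).
\]
Since $\pi$ is proper, $H(P,W)$ is the vanishing cohomology of $W$ on $IP$ at the value $0$. As in the definition of the Hodge spectrum \cite{DL}, the part of $\mathrm{gr}^j_F$ with monodromy eigenvalue $e^{2\pi i\alpha}$, $0\le\alpha<1$, has \emph{index} $j+\alpha$. Let $H^{p,q}(P,W)$ be the part of index $p$ and degree $p+q$, age shifts included, and let $h^{p,q}(P,W)$ be its dimension.

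\begin{lemma}\label{lem:action}
The space $\Phi_G:=\Phi(\cI_G)$ is concentrated in degree $\dim G^*$. We have
\[
H(P,W)\cong\bigoplus_GL_G\otimes\Phi_G ,
\]
compatibly with Hodge structures and monodromy, and $h\in\cH$ acts as $\bigoplus h_G\otimes\mathrm{id}$. In particular, two elements of $\cH$ which agree on $H^*_\CR(P)$ agree on $H(P,W)$.
\end{lemma}

\begin{proof}
By Bertini's theorem, $W^{-1}(0)$ is transverse to all orbits of $U$ except the vertex. So the perverse sheaf $\varphi_W\cI_G[\dim G^*]$ is supported at the vertex. This proves the first claim, and the splitting follows from \eqref{eq:dec}.

The components of $h$ with respect to \eqref{eq:dec} lie in groups $\Ext^e$ between simple perverse sheaves, so $e\ge0$. Those with $e>0$ are killed by $\Phi$, by the first claim. Those with $e=0$ are scalar endomorphisms of a single $\cI_G$. They constitute $h_G$, as one sees on the stalk at $O_G$.
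\end{proof}

We fix a splitting $\Phi_G=\bigoplus_p\Phi_G^p$ by the index, taking the Hodge decomposition when $\Phi_G$ is pure. Then $L_G^i\otimes\Phi_G^p$ has type
\begin{equation}\label{eq:type}
(i+p,\ i+\dim G^*-p).
\end{equation}

\begin{proposition}\label{prop:spec}
For every $G$ and $p$ one has $\dim\Phi_G^p=\dim\check L^p_{G^*}$.
\end{proposition}

\begin{proof}
Write $\Sp$ for the generating function of indices, in a variable $u$, with the sign $(-1)^{\text{degree}}$. It is additive in triangles. For a variety we apply it to cohomology with compact support. For a face $F$ of $\check\s$, let $\ell_F$ be the Hilbert series of $\check L_F$, and let
\[
h_F=(1-u)^{\dim F}\sum_{a\in F\cap M}u^{|a|}
\]
be that of $\check H_F$. Let $O$ be the dense torus of $\Spec\C[F\cap M]$, and $\C_O$ its constant sheaf extended by zero. We first show that
\begin{equation}\label{eq:torus}
\Sp\Phi(\C_O)=(-1)^{\dim F}h_F .
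\end{equation}

This is clear for $F=0$. Let $f=\dim F>0$. We recall the usual computation on a toric resolution (compare \cite{Ste,Stp}). Take a unimodular subdivision of the normal fan of the Newton polyhedron of $W|_O$; its support is the dual cone $F^\vee$. Call a non-zero cone \emph{vertical} if all its rays lie in the interior of $F^\vee$. The function $W$ does not vanish identically on the divisor of a boundary ray, so the nearby cycles of $\C_O$ are zero along such a divisor. By the formula for nearby cycles of a normal crossing divisor \cite{DL}, the class of $\Phi(\C_O)$ is therefore
\[
\sum_{\gamma\text{ vertical}}(-1)^{\dim\gamma-1}\big([O\cap\{W_\Ga=0\}]-[O\cap\{W_\Ga=1\}]\big).
\]
Here $\Ga$ is the compact face of the Newton polyhedron on which $\gamma$ is minimal, and $W_\Ga$ is the part of $W$ supported on $\Ga$.

Fix $\Ga$. Let $C$ be a cross-section of its normal cone, and $C_0$ the face $C\cap\partial F^\vee$. The signs belonging to $\Ga$ add up to the Euler characteristic of the pair $(C\setminus C_0,\partial C\setminus C_0)$. If $\Ga\subset\partial F$, then $C_0$ is a non-empty proper face, both spaces are contractible, and we get $0$. Otherwise $C_0$ is empty and we get $(-1)^{f-1-\dim\Ga}$. The Danilov--Khovanski\u{\i} formula \cite{DK}, in its equivariant form \cite{Stp}, gives
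\[
\Sp\big([O\cap\{W_\Ga=0\}]-[O\cap\{W_\Ga=1\}]\big)=(u-1)^f\sum_{a\in\R_{\ge0}\Ga\cap M}u^{|a|}.
\]
Inclusion--exclusion over the faces $\Ga\not\subset\partial F$ now gives \eqref{eq:torus}.

Let $F=G^*$, and let $g$ denote Stanley's $g$-polynomial. On the orbit belonging to a face $F'\le F$, the complex $\cI_G$ has constant cohomology of Tate type, with Poincar\'e polynomial $g([F',F]^*)$. Hence
\[
\sum_p\dim\Phi^p_G\,u^p=\sum_{F'\le F}(-1)^{\dim F-\dim F'}h_{F'}\,g([F',F]^*).
\]
The stalks of \eqref{eq:dec} for $\check P$ give $h_{F'}=\sum_{F''\le F'}\ell_{F''}\,g([F'',F'])$. By Stanley's identity \cite[Cor.~8.3]{Sta},
\[
\sum_{F''\le F'\le F}(-1)^{\dim F-\dim F'}g([F'',F'])\,g([F',F]^*)=\delta_{F'',F}.
\]
So $\sum_p\dim\Phi^p_G\,u^p=\ell_F$.
\end{proof}

\begin{theorem}\label{thm:GKR}
Let $(P,\check P)$ be a dual pair with $K_P$ and $K_{\check P}$ nef, and let $W,\check W$ be general complex potentials as above. Then for all $p,q\in\Q$
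\[
h^{p,q}(P,W)=h^{n-p,q}(\check P,\check W).
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:action}, \eqref{eq:type} and Proposition~\ref{prop:spec}, a triple $(G,i,j)$ contributes $\dim L^i_G\cdot\dim\check L^j_{G^*}$ to the left side, in type $(p,q)=(i+j,\,i+\dim G^*-j)$. By \eqref{eq:PD}, the triple $(G^*,\dim G^*-j,\dim G-i)$ contributes the same number to $H(\check P,\check W)$, in type $(n-p,q)$.
\end{proof}

If both fans are unimodular, all indices are integers and these are the Hodge numbers of \cite[Def.~0.1]{GKR}. So \cite[Conj.~0.2]{GKR} holds in the nef case, for discs containing no non-zero critical value.

\begin{remark}\label{rem:fail}
The conjecture, as stated there, fails for the pair $(\mathrm{Bl}_0\C^3,\,x_1+x_2+x_3)$ and $(\C^3,\,x_1+x_2+x_3+x_1x_2x_3)$ of \cite[Rem.~0.3]{GKR}. The first model has critical locus $\P^1$, so $h^{1,1}=1$. The second has two ordinary double points, whose vanishing cohomology lies in $\mathrm{gr}_F^1$. So $h^{2,1}=0$, whichever disc is chosen.
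\end{remark}

\section{The Gauss--Manin system of the mirror}\label{sec:GM}

In this section the dual pair is arbitrary.

\subsection{The mirror domain}
Let $B=\K[\s\cap N]$, with monomials $x^k$, and put
\[
\check W=\sum_{k\in S}y_kx^k,\qquad w_k=y^{\Psi(k)}x^k .
\]
The $w_k$ span a finitely generated $\cO$-algebra $B^+$. By convexity of $\omega$, they multiply modulo $t$ as the $\phi_k$ do. Moreover $\check W\equiv\sum w_{b_i}$ modulo $t$. Let $\cU$ be the rigid analytic domain in $I\check P_\K$ given by $|w_{b_i}|\le1$ for all $i$. It is proper over the affinoid of the completion of $B^+$, which is the completion used in \cite{CCIT}.

\begin{lemma}
A critical point of $\check W$ on $I\check P_\K$ lies in $\cU$ if and only if $|\check W|\le1$ there.
\end{lemma}

\begin{proof}
Let $\rho=\max_{k\in S}|y_kx^k|$ at the point. The point lies in $\cU$ exactly when $\rho\le1$, so it suffices to show $|\check W|=\rho$. Assume $\rho>0$. Rescale the coordinates on the torus orbit of the point by rational powers of $t$, so that they become units. The reduction of the point is then a critical point of $\sum c_kx^k$, summed over the $k$ attaining the maximum. The $c_k$ are independent variables, so by Bertini's theorem the critical value of this sum is not zero.
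\end{proof}

\begin{definition}
The \emph{Gauss--Manin system} $\cG^j=\cG^j(\check P,\check W)$ is the $j$-th hypercohomology of $(\Omega^\bullet_\cU,\,z\dd+\dd\check W\wedge)$ on $\cU\times\{|z|\le1\}$, with degrees shifted by twice the age. Its graded connection is induced by
\[
z\nabla_\xi=z\xi+\xi(\check W),\qquad\Gr=z\partial_z+\textstyle\sum\partial_k+n-p,
\]
where $p$ is the degree of a form plus the age.
\end{definition}

\subsection{Splitting over the faces}
For a face $G$ of $\s$, let $K(G)$ be the complex of series $\sum_{k\in G\cap N}w_k\alpha_k$, with $\alpha_k\in\Lambda^\bullet N_G\otimes R^+$ tending to $0$. Its differential is
\begin{equation}\label{eq:diff}
x^k\alpha\ \longmapsto\ z\,x^k\,k\wedge\alpha+\sum_{l\in S\cap G}y_l\,x^{k+l}\,l\wedge\alpha .
\end{equation}
The terms with $k\in G^\circ$ form a subcomplex $K(G^\circ)$. Let $\cK_G$ and $\cK_G^\circ$ be the cohomologies in degree $\dim G$, and put
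\[
\cN_G=\text{the image of }\cK^\circ_G[1/t]\text{ in }\cK_G[1/t].
\]
These modules carry the graded connection given by $z\xi+\xi(\check W|_G)$ and $z\partial_z+\sum\partial_k$.

\begin{lemma}\label{lem:CM}
The complexes $K(G)$ and $K(G^\circ)$ are exact outside degree $\dim G$. The module $\cK_G$ is free over $R^+$, with basis any set of $w_k$ whose $\phi_k$ form a basis of $H_G$.
\end{lemma}

\begin{proof}
Reduce modulo $t$, and filter increasingly by $|k|$ minus the exterior degree. After extension of scalars, the graded complex is the Koszul complex of $A_G$, respectively $A_G^\circ$, for a basis of $M_\C/G^\perp$. By freeness it is exact below the top degree. This proves the claims modulo $t$. They lift because the terms are $t$-adically complete and have no $t$-torsion.
\end{proof}

\begin{theorem}\label{thm:GM}
There is an isomorphism
\[
\cG^j\cong\bigoplus_{2i+\dim G=j}\check L^i_{G^*}\otimes\cN_G
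\]
commuting with all $z\nabla_\xi$. On each summand, $\Gr$ is the grading of $\cN_G$ plus $\dim G^*-i$.
\end{theorem}

We use sheaves on the face poset of $\check\s$. Such a sheaf $\cF$ assigns to each face $F$ a finite graded module $\cF(F)$ over $S_F=\Sym(N_\C/F^\perp)$, with restrictions to smaller faces. Linear forms have degree $1$, and a bar denotes reduction modulo them. The sheaf is \emph{pure} if every $\cF(F)$ is free and surjects onto $\cF(\partial F)=\varprojlim_{F'<F}\cF(F')$; the kernel is written $\cF(F,\partial F)$. By \cite{BBFK,BL}, for each face $F_0$ there is a pure sheaf $\cL^{F_0}$, supported on the faces containing $F_0$, with $\cL^{F_0}(F_0)=S_{F_0}$, such that:
\begin{itemize}
\item[(a)] a pure sheaf $\cF$ is isomorphic to $\bigoplus_FV_F\otimes\cL^F$, where $V_F$ is the image of $\cF(F,\partial F)$ in $\overline{\cF(F)}$;
\item[(b)] for $F>F_0$, the modules $\cL^{F_0}(F)$ and $\cL^{F_0}(F,\partial F)$ are free, with generators in degrees respectively less than and greater than $(\dim F-\dim F_0)/2$.
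\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:GM}]
\emph{Step 1: a complex for each sheaf.} Put $F_k=\check\s\cap k^\perp$ for $k\in\s$. Let $\widehat B$ be the $t$-adic completion of $B^+[z]$, with $t$ inverted. It is flat over $B$. Define
\[
C(\cF)=\widehat B\otimes_B\bigoplus_{k\in\s\cap N}\K x^k\otimes\cF(F_k)\otimes\Lambda^\bullet N_\C ,
\]
where $x^l$ acts by translating $k$ and restricting from $F_k$ to $F_{k+l}$. An element of $\cF(F_k)^i\otimes\Lambda^e$ has cohomological degree $2i+e$, and we put $p=i+e$. In each degree $C(\cF)$ consists of convergent series in the $w_k$. The differential is the sum of \eqref{eq:diff}, for $G=\s$, and the Koszul differential $\kappa$, which takes a vector of $N_\C$ out of the exterior algebra and lets it act on $\cF$. Its square is zero because $k$ acts as zero on $\cF(F)$ for $F\subset k^\perp$. The formulas for $z\nabla_\xi$ and $\Gr$ define endomorphisms of $C(\cF)$, and $C$ is an exact functor.

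Notice that $\kappa$ preserves $p$, while \eqref{eq:diff} raises $p$, and that $p$ is bounded in each degree. So a map of complexes preserving $p$ is a quasi-isomorphism if it is one for $\kappa$.

\emph{Step 2: $\cG$ is the cohomology of $C(\cA)$, where $\cA(F)=\check A_F$.} By relative GAGA and flatness, $\cG$ is computed by the \v Cech complex of the toric charts of $I\check P$, tensored over $B$ with $\widehat B$. For $\gamma\in\check\Si$ write $\gamma_k=\gamma\cap k^\perp$. By Danilov's description of differential forms \cite[\S8.2]{CLS}, the forms on the inertia orbifold of the chart of $\gamma$ are
\[
\bigoplus_{k\in\gamma^\vee\cap N}\K x^k\otimes\langle\check\phi_v:v\text{ a box point of }\gamma_k\rangle\otimes\Lambda^\bullet\gamma_k^\perp .
\]
They form a subcomplex of
\[
C_\gamma=\bigoplus_{k\in\gamma^\vee\cap N}\K x^k\otimes\C[\gamma_k\cap M]\otimes\Lambda^\bullet N_\C ,
\]
with the differential of Step 1. As $\gamma_k$ is simplicial, $\C[\gamma_k\cap M]$ is free over $\Sym(N_\C/\gamma_k^\perp)$ on the box points. So the inclusion is a $B$-linear quasi-isomorphism for $\kappa$. It is compatible with restriction to faces of $\gamma$.

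Fix $k\in N$ and $a\in\check\s\cap M$ with $\langle a,k\rangle=0$. The monomial $x^k\check\phi_a$ occurs in $C_\gamma$ exactly when $a\in\gamma$ and $k\in\gamma^\vee$. Its \v Cech complex is thus the weight $k$ part of the \v Cech complex of the structure sheaf on the orbit closure of the smallest cone containing $a$. The fan of this orbit closure has convex support. By Demazure vanishing \cite[Thm.~9.2.3]{CLS} there is no higher cohomology, and $H^0$ is one-dimensional if $k\in\s$ and zero otherwise. Hence the \v Cech complex of the $\widehat B\otimes_BC_\gamma$ resolves $C(\cA)$. All these maps commute with $z\nabla_\xi$ and $\Gr$.

\emph{Step 3: decomposition.} The sheaf $\cA$ is pure, with $\cA(F,\partial F)=\check A_F^\circ$. By (a), $\cA\cong\bigoplus_F\check L_F\otimes\cL^F$. Fix $G$, and put $F_0=G^*$, $\cL=\cL^{F_0}$ and $g=\dim G$. It remains to show that $C(\cL)$ has cohomology $\cN_G$, in degree $g$. The formula for $\Gr$ then follows from $n-p=n-g-i$.

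Let $T$ be a finite free graded $S_F$-module. Let $T^!_F$ be the sheaf equal to $T$ at $F$ and zero elsewhere. Let $T^*_F$ be the sheaf equal to $T$ on all faces containing $F$ and zero elsewhere. A choice of generators of $T$ gives a quasi-isomorphism $\overline T\otimes\Lambda^\bullet F^\perp\subset T\otimes\Lambda^\bullet N_\C$ for $\kappa$. Therefore
\[
C(T^!_F)\simeq\overline T\otimes K((F^*)^\circ)[1/t],\qquad C(T^*_F)\simeq\overline T\otimes K(F^*)[1/t].
\]
By Lemma~\ref{lem:CM}, in both cases a generator of $T$ of degree $i$ contributes only to cohomological degree $2i+n-\dim F$.

Consider the natural maps $(S_{F_0})^!_{F_0}\hookrightarrow\cL\twoheadrightarrow(S_{F_0})^*_{F_0}$. The cokernel of the first is an iterated extension of the sheaves $\cL(F)^!_F$, $F>F_0$. By (b), its complex has cohomology only in degrees $<g$. So $C(\cL)$ is exact in degrees $>g$, and $\cK_G^\circ[1/t]\to H^gC(\cL)$ is onto.

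Filter the kernel of the second map by the subsheaves of sections vanishing on all faces of dimension less than a given number. Since $\cL$ is pure, the graded pieces are sums of the sheaves $\cL(F,\partial F)^*_F$, $F>F_0$. By (b), their complexes have cohomology only in degrees $>g$. So $C(\cL)$ is exact in degrees $<g$, and $H^gC(\cL)\to\cK_G[1/t]$ is injective. Hence $H^gC(\cL)=\cN_G$.
\end{proof}

\section{The mirror theorem for dual pairs}\label{sec:mirror}

Put $D_l=D_i$ if $l=b_i$, and $D_l=0$ for the other $l\in S$. For $k\in\s\cap N$ define
\begin{equation}\label{eq:I}
I(x^k)=\sum_\lambda\ \prod_{l\in S}y_l^{\lambda_l}\,\frac{\prod_{c\le0,\ c-\lambda_l\in\Z}(D_l+cz)}{\prod_{c\le\lambda_l,\ c-\lambda_l\in\Z}(D_l+cz)}\ \phi_{v(\lambda)} .
\end{equation}
The sum is over $\lambda\in\Q^S$ such that $k+\sum\lambda_ll=0$, such that $\lambda_l\in\Z_{\ge0}$ unless $l$ is some $b_i$, and such that the $b_i$ with $\lambda_{b_i}\notin\Z$ span a cone of $\Si$. The box point $v(\lambda)$ is $k+\sum\lceil\lambda_l\rceil l$. We need the non-equivariant limit of the mirror theorem for semi-projective toric stacks, specialized to our parameters.

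\begin{theorem}[{Coates--Corti--Iritani--Tseng \cite[Thm.~1.1 and \S4]{CCIT}}]\label{thm:CCIT}
There is a homogeneous $\tau^*\in H_\s\otimes t\cO$, the \emph{mirror map}, such that $\Theta=M_P(\tau^*)^{-1}\circ I$ defines an isomorphism $\cK_\s\to H_\s\otimes R^+$. It takes the graded connection of $\cK_\s$ to the quantum connection of $P$ at $\tau^*$.
\end{theorem}

Modulo $t$, only $\lambda=-\Psi(k)$ contributes to $I(w_k)$. So
\begin{equation}\label{eq:lead}
\Theta(w_k)\equiv\phi_k+z\cdot(\text{classes of degree}<|k|)\pmod t .
\end{equation}

\begin{proposition}\label{prop:narrow}
For every face $G$, the map $\Theta$ induces an isomorphism of graded connections $\cN_G\cong L_G\otimes R$.
\end{proposition}

\begin{proof}
We claim that the restriction of $I(x^k)$ to $H_G$ vanishes if $k\notin G$, and has coefficients in $L_G$ if $k\in G^\circ$. For a given $\lambda$ let $J=\{i:\lambda_{b_i}\notin\Z_{\ge0}\}$. The term of $\lambda$ contains the factor $D_i$ whenever $\lambda_{b_i}\in\Z_{<0}$. So it vanishes unless the $b_i$, $i\in J$, span a cone of $\Si$. In that case it is a multiple of some $\phi_{k'}$ with $k'$ in the relative interior of this cone. Suppose it survives in $H_G$. Then $b_i\in G$ for all $i\in J$, so the right side of
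\[
k+\sum_{\lambda_l>0}\lambda_l\,l=\sum_{\lambda_{b_i}<0}(-\lambda_{b_i})\,b_i
\]
lies in $G$. As $G$ is a face, all summands on the left lie in $G$, and in particular $k\in G$. If $k\in G^\circ$, both sides lie in $G^\circ$. The cone of $J$ then meets $G^\circ$, and $k'\in G^\circ$. This proves the claim.

The operator $M_P(\tau^*)$ descends to $H_G$, preserves $L_G$ and is the identity modulo $t$. So the claim also holds for $\Theta(w_k)$. Now $\cK_G$ is the quotient of $\cK_\s$ by the series supported outside $G$. Hence $\Theta$ induces a map of graded connections $\cK_G\to H_G\otimes R^+$. It is an isomorphism by \eqref{eq:lead} and Lemma~\ref{lem:CM}. It sends the image of $\cK_G^\circ$ into $L_G\otimes R^+$, and onto it by \eqref{eq:lead} and Nakayama's lemma.
\end{proof}

When $K_{\check P}$ is nef, the \emph{quantum connection of $(P,W)$} is defined on $H(P,W)\otimes R$ by \eqref{eq:qc}, with $M_P(\tau)$ and $D_\xi$ acting through $\cH$.

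\begin{theorem}\label{thm:LG}
Let $(P,\check P)$ be a dual pair with $K_{\check P}$ nef, and $W$ as in \S\ref{sec:hodge}. For every $j$ there is an isomorphism of graded connections
\[
\bigoplus_{q-p=j}H^{p,q}(P,W)\otimes R\ \cong\ \cG^{n+j}(\check P,\check W),
\]
where the left side carries the quantum connection at $\tau^*$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:action}, the quantum connection of $(P,W)$ is the direct sum of the connections $\Phi_G^{p'}\otimes(L_G\otimes R)$. By \eqref{eq:type}, such a summand has $q-p=\dim G^*-2p'$, and its grading is that of $L_G\otimes R$ plus $p'$. Put $i=\dim G^*-p'$. By Proposition~\ref{prop:spec} and \eqref{eq:PD} we may choose an isomorphism of vector spaces $\Phi^{p'}_G\cong\check L^i_{G^*}$. Proposition~\ref{prop:narrow} then identifies the summand with $\check L^i_{G^*}\otimes\cN_G$. In Theorem~\ref{thm:GM} the latter occurs in degree $2i+\dim G=n+q-p$, with grading shifted by $\dim G^*-i=p'$.
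\end{proof}

\section{Mirror partners of complete intersections}\label{sec:CI}

Let $X$ be a projective toric orbifold with ray generators $v_i$. Let $E$ be a sum of $r$ nef line bundles $\cO_X(\sum_ia_{ij}D_i)$ pulled back from the coarse space, with Newton polytopes $\Delta_j$. Let $Y$ be the zero locus of a general section $s$ of $E$, and $d=\dim X-r$. We assume that $\det E$ is big. This costs nothing: for an ample line bundle $A$, the orbifold $X$ is a general member of the nef and big system $\cO(1)$ on $\P(\cO\oplus A)$.

Let $\pr:P\to X$ be the total space of $E^\vee$, of dimension $n=d+2r$. Its rays are generated by $(v_i,a_{i1},\dots,a_{ir})$ and $(0,e_j)$. The support $\s$ of its fan is dual to the cone $\check\s$ over the \emph{Cayley polytope}, the convex hull of the $\Delta_j\times\{e_j\}$. Any regular lattice triangulation of this polytope gives a dual pair $(P,\check P)$ with $K_{\check P}=0$. We call $(\check P,\check W)$ a \emph{mirror partner} of $Y$.

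The section $s$ defines a fibrewise linear function $W$ on $P$, which is a potential as in \S\ref{sec:hodge}. Consider the composition
\[
\iota:\ H^{*-2r}(IY)=H^*_{IY}(IX)\xrightarrow{\ \pr^*\ }H^*_{\{\re W\le0\}}(IP)\longrightarrow H(P,W).
\]
Locally $W=\sum u_js_j$, with fibre coordinates $u_j$. So $W$ is Morse--Bott along $IY$, and its vanishing cycles are generated by the Thom class of $\{s=0\}$. Thus $\iota$ is an isomorphism. It factors through cohomology with supports in $\{W=0\}$, so it respects Hodge structures. The ages on $IP$, $IX$ and $IY$ agree, and we get
\begin{equation}\label{eq:iota}
\iota:\ H^{p,q}_\CR(Y)\cong H^{p+r,q+r}(P,W).
\end{equation}

\subsection{Quantum Serre duality for all classes}
For $X$ and $Y$ we use $Q^\beta=(-1)^{c_1(E)\cdot\beta}y^\beta$. Let $\cM$ be one of the spaces of stable maps to $X$ in \eqref{eq:M}. On $\cM$ there is a vector bundle $E_\beta$ with fibres $H^0(C,f^*E)$, and it surjects onto $\ev_1^*E$ and onto $\ev_2^*E$. The kernel $E'_\beta$ of the first surjection has rank $c_1(E)\cdot\beta$. Let $\widetilde M(\tau)$ be the operator on $H^*_\CR(X)=H_\s$ obtained by inserting the Euler class $e(E'_\beta)$ in \eqref{eq:M} for $Z=X$.

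The quantum Serre theorem, due to Coates and Givental \cite{CG} and for orbifolds to Tseng \cite{Tseng}, states that
\begin{equation}\label{eq:QS}
\widetilde M(\tau)=M_P(\tau^*),\qquad\text{where }\widetilde M(\tau)1=1+\tau^*/z+O(z^{-2}).
\end{equation}
For this form see \cite[Thm.~2.11(3)]{IMM} and \cite{Sho}: the operator $\widetilde M$ is the non-equivariant limit of the Euler-twisted operator conjugated by $e(E)$. The difference $\tau^*-\tau$ is a homogeneous series involving only $\beta\ne0$. So $\tau\mapsto\tau^*$ is a bijection of $H_\s\otimes t\cO$, which preserves homogeneity in both directions.

\begin{theorem}\label{thm:serre}
On the whole of $H^*_\CR(Y)$ one has $\iota\circ M_Y(\tau)=M_P(\tau^*)\circ\iota$.
\end{theorem}

\begin{proof}
For each term of \eqref{eq:M} we construct an element $h\in\cH$ which acts on $H_\s$ as that term of $\widetilde M(\tau)$, and on $H(P,W)$ as that term of $M_Y(\tau)$. The theorem then follows from \eqref{eq:QS} and the last assertion of Lemma~\ref{lem:action}. A term is given by $\cM$ and a class $\eta\in H^*(\cM)$, a product of a power of $\psi_2$ and of pull-backs at the extra markings.

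\emph{Step 1: the correspondence.} Let $V$ be the total space of $E_\beta^\vee$. For $i=1,2$ let $V_i\subset V$ be the subbundle $\ev_i^*E^\vee$, with Thom class $\theta_i\in H^*_{V_i}(V)$ and proper map $p_i:V_i\to IP$. We claim that $\pi p_1=\pi p_2$ on $V_1\cap V_2$.

A point of $V_1\cap V_2$ is a stable map $f:C\to X$ with covectors $u_1,u_2$ of $E$ at the first two markings $x_1,x_2$, which define the same functional on $H^0(C,f^*E)$. Let $C_0\subset C$ be the chain of components joining $x_1$ to $x_2$, and consider one summand of $f^*E$. It has non-negative degree on each component of the tree $C$, so its sections on $C_0$ extend to $C$. If its degree on $C_0$ is positive, its sections separate $x_1$ from $x_2$, and the corresponding components of $u_1,u_2$ vanish. Otherwise it is trivial on $C_0$, and these components are the values of one section of its dual. So $f|_{C_0}$ lifts to a complete connected curve in $P$ joining $u_1$ to $u_2$. As $U$ is affine, the claim follows.

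Let $\mu=\eta\cap[\cM]^\vir$, with pull-backs $\mu_V$ and $\mu_{V_2}$ in Borel--Moore homology. Put $\epsilon=(-1)^{c_1(E)\cdot\beta}$. The class $\epsilon\,\theta_1\theta_2\cap\mu_V$ lives on $V_1\cap V_2$. Let $h$ be its push-forward to $IP\times_UIP$, with the same convention for $p_{2*}$ as for $\ev_{2*}$. For a class $\alpha$ on $IX$, with or without supports, convolution gives
\begin{equation}\label{eq:conv}
h(\pr^*\alpha)=p_{2*}\big(\zeta|_{V_2}\cap\mu_{V_2}\big),\qquad\zeta=\epsilon\,\ev_1^*\alpha\cup\theta_1 .
\end{equation}

\emph{Step 2: the action on $H_\s$.} Forgetting supports, $\epsilon\theta_1=\epsilon\,e((E'_\beta)^\vee)=e(E'_\beta)$. So \eqref{eq:conv} equals $\pr^*\ev_{2*}(\ev_1^*\alpha\,e(E'_\beta)\cap\mu)$, which is the term of $\widetilde M(\tau)$.

\emph{Step 3: the action on $H(P,W)$.} The section $s$ induces a section $s_\beta$ of $E_\beta$, whose zero locus is the space $\cM_Y$ of stable maps to $Y$. Write $e(E_\beta,s_\beta)\in H^*_{\cM_Y}(\cM)$ for the localized Euler class. Then $e(E_\beta,s_\beta)\cap[\cM]^\vir=[\cM_Y]^\vir$ by \cite{KKrP}; see \cite[\S2]{Iri} for orbifolds. Let $W_\beta:V\to\C$ be the fibrewise linear function given by $s_\beta$. It restricts to $W\circ p_i$ on $V_i$.

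Choose a Hermitian metric on $E_\beta$, and let $s^\dagger:\cM\to V$ be the continuous section dual to $s_\beta$, so that $W_\beta\circ s^\dagger=|s_\beta|^2$. The set $\{\re W_\beta>0\}$ is a bundle of half-spaces over $\cM\setminus\cM_Y$. Hence pull-back gives an isomorphism
\begin{equation}\label{eq:red}
H^*_{\cM_Y}(\cM)\cong H^*_{\{\re W_\beta\le0\}}(V),
\end{equation}
whose inverse is $(s^\dagger)^*$.

Let $a\in H^*(IY)$, extended to a neighbourhood of $IY$, and take $\alpha=a\cup e(E,s)\in H^*_{IY}(IX)$. Then $\zeta$ is supported on the part of $V_1$ over $\ev_1^{-1}(IY)$, where $W_\beta=0$. So $\zeta$ defines a class in \eqref{eq:red}. Let $s'$ be the orthogonal projection of $s_\beta$ to $E'_\beta$. The image of $s^\dagger$ in $V/V_1=(E'_\beta)^\vee$ is the Hermitian dual of $s'$. Hermitian duality changes the orientation by $\epsilon$, so $(s^\dagger)^*\theta_1=\epsilon\,e(E'_\beta,s')$. Therefore
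\[
(s^\dagger)^*\zeta=\ev_1^*a\cup\ev_1^*e(E,s)\cup e(E'_\beta,s')=\ev_1^*a\cup e(E_\beta,s_\beta).
\]
With supports in $\{\re W\le0\}$, we may thus replace $\zeta$ in \eqref{eq:conv} by the pull-back of this class. We get
\[
h(\iota a)=\iota\,\ev_{2*}\big(\ev_1^*a\cup\eta\cap[\cM_Y]^\vir\big),
\]
which is the term of $M_Y(\tau)$.
\end{proof}

\subsection{$A$-side mirroring}

\begin{theorem}\label{thm:A}
Let $Y\subset X$ be as above, of any Kodaira dimension, and let $(\check P,\check W)$ be a mirror partner. There is a homogeneous $\tau\in H^*_\CR(X)\otimes t\cO$ and, for every $j$, an isomorphism of graded connections
\[
\bigoplus_{q-p=j}H^{p,q}_\CR(Y)\otimes R\ \cong\ \cG^{n+j}(\check P,\check W),
\]
where the left side carries the quantum connection of $Y$ at $\tau$.
\end{theorem}

\begin{proof}
Choose $\tau$ so that $\tau^*$ is the mirror map of Theorem~\ref{thm:CCIT}. The map $\iota$ commutes with the $D_i$. By Theorem~\ref{thm:serre} and \eqref{eq:qc}, it identifies the quantum connection of $Y$ at $\tau$ with that of $(P,W)$ at $\tau^*$. Since $K_{\check P}=0$, Theorem~\ref{thm:LG} applies. By \eqref{eq:iota} the two operators $\Gr$ differ by the constant $r$, which we subtract on $\cG$ when comparing with $Y$.
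\end{proof}

The next statement is the analogue, in every Kodaira dimension, of the prediction of Katzarkov, Kontsevich and Pantev \cite{KKP} for the monodromy of mirrors of Fano manifolds.

\begin{corollary}\label{cor:mon}
Assume that $X$ is smooth. On $\cG^j|_{z=1}$, the connection $\nabla_{t\partial_t}$ is regular at $t=0$ and has unipotent monodromy. If $\mathsf W$ is the monodromy weight filtration centred at $0$, then
\[
h^{p,q}(Y)=\dim\mathrm{gr}^{\mathsf W}_{d-p-q}\,\cG^{n+q-p}|_{z=1}.
\]
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:A} and \eqref{eq:qc}, the connection preserves the lattice $H^*(Y)\otimes\cO$. Its residue is the cup product with the ample class $\sum\omega(b_i)D_i$. Now apply the hard Lefschetz theorem.
\end{proof}

\subsection{$B$-side mirroring}
Exchange the roles of $P$ and $\check P$ in \S\ref{ssec:par}, taking as parameter set all lattice points of the Cayley polytope. The potential $W$ on $P_\K$ then defines the generic complete intersection $Y_\K$. Put
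\[
\cR^j(Y)=\HH^j\big(IY_\K,(\Omega^\bullet[z],z\dd)\big)\otimes_{\K[z]}R,
\]
with age shifts. This is the Rees module of the Hodge filtration on $H^j_\CR(Y_\K)$, with the usual Gauss--Manin connection.

\begin{lemma}\label{lem:dwork}
One has $\cG^{j+2r}(P,W)\cong\cR^j(Y)$, compatibly with the connections. Up to an additive constant, $\nabla_{z\partial_z}$ corresponds to the grading of the Rees module.
\end{lemma}

\begin{proof}
For the algebraic complex $(\Omega^\bullet_{IP}[z],z\dd+\dd W\wedge)$ this is Dwork's comparison (see \cite{AS}), which we recall. The complex relative to $IX$ is the Koszul complex of the operators $z\partial/\partial u_j+s_j$. It is graded by $\deg u_j=\deg z=1$, and the $s_j$ form a regular sequence along $IY$. So it is exact below degree $r$. The map
\[
u^\alpha\dd u\longmapsto\prod_j\alpha_j!\,(-z/s_j)^{\alpha_j+1}
\]
identifies its top cohomology with the Rees module of the local cohomology sheaf of $IY$, filtered by pole order. It takes $z\xi+\xi(W)$ to $z\xi$, and $z\partial_z-W/z$ to $z\partial_z$. The residue identifies the de Rham complex of this Rees module with $(\Omega^\bullet_{IY}[z],z\dd)[-r]$.

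It remains to see that the resulting map $\cR^j(Y)\to\cG^{j+2r}(P,W)$ is bijective. Both sides are finite and free in every degree, by Hodge theory and by Theorem~\ref{thm:GM} with Proposition~\ref{prop:narrow}. Modulo $z$, the map is the completion of the hypercohomology of $(\Omega^\bullet,\dd W\wedge)$. This is a coherent module supported at the vertex of $U$, which lies in the affinoid. So the map is bijective modulo $z$. It commutes with $\nabla_{z\partial_z}$, which has a pole only at $z=0$. Hence its determinant has no zero on $|z|\le1$.
\end{proof}

\begin{theorem}\label{thm:B}
Assume that $K_X+c_1(E)$ is nef, and give $\check W$ general complex coefficients as in \S\ref{sec:hodge}. Then
\[
h^{p,q}_\CR(Y)=h^{d-p+r,\,q+r}(\check P,\check W).
\]
Moreover, for every $j$, the quantum connection on $\bigoplus_{q-p=j}H^{p,q}(\check P,\check W)\otimes R$ at the mirror map of $\check P$ is isomorphic to $\cR^{d+j}(Y)$, with gradings matching as in Lemma~\ref{lem:dwork}.
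\end{theorem}

\begin{proof}
The class $K_P=\pr^*(K_X+c_1(E))$ is nef. The first claim follows from Theorem~\ref{thm:GKR} and \eqref{eq:iota}. The second follows from Theorem~\ref{thm:LG} for $(\check P,P)$ and Lemma~\ref{lem:dwork}.
\end{proof}

\begin{corollary}\label{cor:BB}
Let $Y,\check Y$ be a Batyrev--Borisov mirror pair of dimension $d$, taken in any projective simplicial crepant toric models. For every $j$, the quantum connection on $\bigoplus_{q-p=j}H^{p,q}_\CR(Y)\otimes R$ at the mirror map is isomorphic to $\cR^{d+j}(\check Y)$, with gradings matching as in Lemma~\ref{lem:dwork}.
\end{corollary}

\begin{proof}
The Cayley cones of dual nef partitions are dual \cite{BB97}. So the total spaces attached to $Y$ and $\check Y$ form a dual pair with trivial canonical classes. Combine Theorem~\ref{thm:A} for $Y$ with Lemma~\ref{lem:dwork} for $\check Y$.
\end{proof}

\section{Further examples, remarks and open problems}\label{sec:open}

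\begin{example}[Projective hypersurfaces and framed duality]\label{ex:Pn}
Let $Y\subset\P^{n-1}$ have degree $\delta$, and choose a framing $\sum a_iD_i$ of this degree in the sense of \cite{Rossi}. On the dense torus of $\check P$ we have
\[
\check W=y_0x_0+\sum_iy_i\,x_0^{a_i}x^{v_i}.
\]
For the framing $(1,\dots,1,\delta-n+1)$ of \cite[\S5]{Rossi}, the Laurent superpotential of framed duality is the restriction of $\check W$ to $x_0=1$. In torus coordinates this restriction does not depend on $\delta$; the degree is recorded by the exponents of $x_0$. Another framing of the same degree changes $\check W$ only by an automorphism of the torus.

For the trivial triangulation, $\check P$ is the quotient of $\C^n$ by $\mu_\delta^n\cap\mathrm{SL}_n$, and $\check W=\sum y_iX_i^\delta+y_0X_1\cdots X_n$. If $\delta>n$, the domain $\cU$ omits $\delta-n$ critical points in the torus. Only $G=\s$ and $G=0$ have $L_G\ne0$. The first gives the ambient cohomology, of rank $n-1$. The second gives the twisted sectors supported at the origin, which match the primitive cohomology. For the plane quartic, $\cG^2,\cG^3,\cG^4$ have ranks $3,2,3$.
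\end{example}

\begin{example}[Non-toric classes with quantum corrections]\label{ex:nonic}
Let $Y$ be the Calabi--Yau threefold of degree $9$ in the crepant resolution of $\P(1,1,1,3,3)$. The singular line gives a three-dimensional face $G$ with $P_G=K_{\P^2}$, and $L_G$ has one generator in each of the degrees $1$ and $2$. The face $G^*$ is the cone over a segment of length $3$, so $\dim\Phi_G=2$. Hence the non-toric part of $H^{1,1}(Y)\oplus H^{2,2}(Y)$ carries two copies of the narrow quantum connection of $K_{\P^2}$. By Corollary~\ref{cor:BB} they form a direct summand of the variation of Hodge structure on $H^3(\check Y)$.
\end{example}

We close with the limits of these results, each of which is an open problem.
\begin{enumerate}
\item The connections act on the whole cohomology, but their parameters are classes restricted from $X$. Deformations in non-toric directions are not treated.
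\item The isomorphisms depend on a choice of $\Phi_G\cong\check L_{G^*}$. We have not compared pairings or integral structures, which should restrict this choice.
\item Theorem~\ref{thm:B} assumes that $K_X+c_1(E)$ is nef. Otherwise one should use the vanishing cycles at all bounded critical values, and by Remark~\ref{rem:fail} their Hodge filtration does not give the right grading.
\item The line bundles are nef and Cartier. The generalized complete intersections discussed in \cite[\S8.2]{Rossi} are not covered in general.
\end{enumerate}

\end{document}
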